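\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On Global Regular Solutions to Coagulation--Fragmentation Equations with Size-Dependent Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global well-posedness of coagulation--fragmentation equations with size-dependent diffusion, for large data and in every space dimension. If the size moments of the initial datum are bounded and integrable in space, they remain so on every finite time interval, and the solution is unique among weak solutions. For diffusivities bounded above and below, this holds for all collision kernels of at most linear growth, which is the optimal power. We also treat diffusivities that vanish for large sizes, including Smoluchowski's Brownian coefficients in three dimensions. Sizes may be discrete or continuous, and clusters may break up spontaneously or in collisions.

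As a consequence, in the discrete case the McKean--Vlasov SDE of Nemytskii-type that describes a tagged unit of mass has a unique strong solution.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
The subject of this paper is the infinite reaction--diffusion system
\begin{equation}\label{discrete}
\partial_t f^i-a(i)\Delta f^i=\frac12\sum_{j<i}K(j,i-j)f^jf^{i-j}-f^i\sum_{j\ge1}K(i,j)f^j+\sum_{j>i}B(j)\beta(j,i)f^j-B(i)f^i,
\end{equation}
$i\in\N$, together with its continuous analogue. It is posed on $\Omega=\R^d$, or on a smooth bounded connected domain $\Omega\subset\R^d$ with homogeneous Neumann conditions. The unknown $f^i_t(x)\ge0$ is the concentration of clusters of size $i$. These diffuse with coefficient $a(i)$, merge with clusters of size $j$ at rate $K(i,j)$, and break up at rate $B(i)$. A cluster of size $j\ge2$ produces on average $\beta(j,i)$ fragments of size $i$, where $\sum_{i<j}i\beta(j,i)=j$, and $B(1)=0$. For Brownian spheres in $\R^3$, the coefficients of Smoluchowski \cite{Smol} are, up to constants,
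\begin{equation}\label{brownian}
a(i)=i^{-1/3},\qquad K(i,j)=(i^{-1/3}+j^{-1/3})(i^{1/3}+j^{1/3}).
\end{equation}

Without the space variable, the threshold for good behavior is classical. Global mass-conserving solutions exist if $K(i,j)\le C(i+j)$ \cite{BC}. For pure coagulation with $K(i,j)=(ij)^{\gamma/2}$, $1<\gamma<2$, mass is lost in finite time \cite{EMP}. With size-dependent diffusion, the corresponding question is the following.

\begin{quote}
Below this threshold, does \eqref{discrete} have a global solution with bounded mass density for large data in dimension $d\ge2$, and is it the only weak solution?
\end{quote}

The difficulty is visible in the moments $\rho_k=\sum_i i^kf^i$. The mass density solves $\partial_t\rho_1=\Delta(\bar a\rho_1)$, where $\bar a$ is an average of the $a(i)$ about which only pointwise bounds are known. Equations of this form have unbounded solutions \cite{PS}. On the other hand, for $K(i,j)=i+j$ the equation for $\rho_2$ contains the source $2\rho_1\rho_2$, and the usual uniqueness proofs need $\rho_2\in L^\infty$.

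To our knowledge, the question has remained open for the additive kernel with general diffusivities bounded above and below, even without fragmentation. It has also remained open for the coefficients \eqref{brownian} with general fragmentation. We answer it affirmatively in both cases.

\subsection{Goals of this paper}\label{section.goals}
We use a formulation that contains discrete and continuous sizes and allows collisions with several products. Clusters carry a label $u$ in a standard Borel space $E$ with a $\sigma$-finite measure $du$. We are given measurable functions
\[
m:E\to[1,\infty),\qquad a:E\to(0,1],\qquad B:E\to[0,\infty),\qquad K:E\times E\to[0,\infty),
\]
and we call $m(u)$ the weight of $u$. Finite kernels $\nu(u,v,dw)$ and $\beta(u,dw)$ describe the mean products of a collision and of a break-up. Both $K$ and $\nu$ are symmetric in $(u,v)$. For every null set $A\subset E$, we require $\nu(\cdot,\cdot,A)=0$ and $\beta(\cdot,A)=0$ almost everywhere. The equation is
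\begin{equation}\label{CFD}\tag{CFD}
\partial_tf^u=a(u)\Delta f^u+Q^u(f),\qquad Q^u(f):=G^u(f)-\Lambda^u(f)f^u,\qquad u\in E,
\end{equation}
where, at each point $(t,x)$,
\begin{align*}
\Lambda^u(f)&:=\int K(u,v)f^v\,dv+B(u),\\
G^w(f)\,dw&:=\frac12\iint K(u,v)\,\nu(u,v,dw)\,f^uf^v\,du\,dv+\int B(u)\,\beta(u,dw)\,f^u\,du.
\end{align*}
System \eqref{discrete} is the case $E=\N$, $m(i)=i$, $\nu(i,j,\cdot)=\delta_{i+j}$. For bounded $a$, the normalization $a\le1$ is a choice of time unit.

Theorem~\ref{thm.existence} provides a global solution of \eqref{CFD} all of whose moments are bounded. Theorem~\ref{thm.uniqueness} shows that there is no other weak solution. For discrete sizes the solution is smooth (Corollary~\ref{cor.smooth}), and it determines the unique strong solution of a McKean--Vlasov SDE (Theorem~\ref{thm.sde}).

Our starting point is an idea that Grube, Pang and R\"ockner \cite{GPR} use for graphon McKean--Vlasov equations of Nemytskii-type. They study a family of Fokker--Planck equations indexed by a label, coupled by a kernel through the values of the densities at the same point. For uniqueness they apply $(1-\Delta)^{-1}$, which turns diffusion into a dissipative term of order zero. They then integrate over the labels, so that this term absorbs the interaction.

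Equation \eqref{CFD} has the same type of coupling, and we use this mechanism to control moments. The function $U=(\mu-\Delta)^{-1}\int m(v)f^v\,dv$ satisfies, for every label $u$,
\begin{equation}\label{idea}
(\partial_t+a(u)\Delta)U\le-\int\big(a(u)+a(v)\big)m(v)f^v\,dv+C_\mu U.
\end{equation}
Up to a constant, the integral dominates the relative growth rate of a cluster with label $u$.

Two more ingredients lead from \eqref{idea} to pointwise bounds. First, we test the equation with a geometric mean of $U$ and a Green function. This gives almost scale-critical local bounds for all moments. Second, we construct an explicit function that is a supersolution for all diffusivities in an interval $[\lambda,1]$ at once. It improves the local bound for the first moment by an exponent that depends polynomially on $\lambda$. Interpolation between the two estimates makes the collision term subcritical.

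\subsection{Literature}
Global weak solutions were constructed by Lauren\c{c}ot and Mischler \cite{LM1,LM2}. Wrzosek \cite{Wr} bounded the individual concentrations when coagulation dominates fragmentation, and the mass density when $a(i)$ is eventually constant. For bounded kernels, Amann \cite{Am} proved local well-posedness, with global existence if $d=1$ or if diffusion does not depend on size. Amann and Walker \cite{AW} obtained further local and small-data results.

Ca\~nizo, Desvillettes and Fellner \cite{CDF} proved $\rho_1\in L^2$ by duality. They deduced mass conservation for kernels slightly below linear growth, and constructed weak solutions with collisional breakage. Breden, Desvillettes and Fellner \cite{BDF} proved smoothness of the moments for pure coagulation, when $K$ is sublinear and $a(i)$ has a positive limit. Breden \cite{Br} extended the duality approach to strong fragmentation, with diffusivities bounded away from zero. His results allow some superlinear kernels, which we do not treat.

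The closest earlier result is due to Hammond and Rezakhlou's collaboration \cite{HR}. For pure coagulation on $\R^d$, it gives bounded moments and uniqueness if $a$ is non-increasing, satisfies power bounds, and $K(i,j)=o\big((a(i)+a(j))(i+j)\big)$. Related results are in \cite{No04}, and in \cite{Re}, where the bounds depend on the total increase of $a$. These arguments use that the size of a cluster can only grow. We add fragmentation to the setting of \cite{HR}. In two further regimes, one of which reaches linear growth, we also remove monotonicity and allow collisional breakage.

For finitely many species with quadratic reactions and mass control, global regularity in all dimensions is known \cite{Ka,So,CGV,FMT}; see \cite{BDD1,BDD2} for recent simplified approaches. A key step in \cite{CGV,FMT,BDD1} is the H\"older continuity of a potential of the mass density. For non-degenerate diffusion, Step~2 in Section~\ref{section.claim} is a version of that estimate. The explicit exponent in \cite{BDD1} is exponentially small in the ratio of the diffusivities, while our treatment of vanishing diffusivities needs polynomial dependence.

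We borrow several other ideas. A higher moment is paired with a potential of the mass density already in \cite{HR}. The use of a small potential to control exponential growth goes back to Khasminskii \cite{Kh}. Our test function in case (c) below adapts the monotonicity argument of \cite{No04,HR}. The one-sided uniqueness proof is in the spirit of \cite{No99}. A tagged particle process for a spatially mollified equation was studied in \cite{DF}, and our passage to a strong solution by freezing the densities follows \cite{GPR}.

\subsection{Structure of the paper}
Section~\ref{section.def} defines solutions and Section~\ref{section.main} states the results. Section~\ref{section.trunc} introduces an approximation. Existence is proved in Section~\ref{section.existence}, on the basis of a local moment estimate established in Section~\ref{section.claim}. Sections~\ref{section.uniqueness}, \ref{section.smooth} and \ref{section.sde} treat uniqueness, smoothness and the SDE. The appendices contain standard facts on the heat equation and a Gronwall lemma.

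\subsection{Notation}
\textit{Moments.} We fix an arbitrary $T\in(0,\infty)$. For a function $f=f^u(x)$ we write
\[
\langle\varphi,f\rangle:=\int_E\varphi(u)f^u\,du,\qquad\rho_k:=\langle m^k,f\rangle\quad(k\in\R),\qquad\|f\|:=\int_\Omega\langle m,|f|\rangle\,dx.
\]
If $f\ge0$, then $\rho_k$ is non-decreasing in $k$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. We set $\nu\varphi(u,v):=\int\varphi(w)\,\nu(u,v,dw)$ and $\beta\varphi(u):=\int\varphi(w)\,\beta(u,dw)$. Whenever the gain and loss integrals converge,
\begin{equation}\label{weakform}
\langle\varphi,Q(f)\rangle=\frac12\iint K\big[\nu\varphi(u,v)-\varphi(u)-\varphi(v)\big]f^uf^v\,du\,dv+\big\langle B(\beta\varphi-\varphi),f\big\rangle.
\end{equation}

\textit{Heat semigroup.} If $\Omega$ is bounded, $\Delta$ always carries the Neumann condition. We write $P_t=e^{t\Delta}$, and $g(t,x,y)$ for its kernel.

\textit{Constants.} The symbol $\lesssim$ hides a constant that depends only on $T$, $\Omega$, and the constants and bounds in (H1)--(H4) below. Further dependences are shown as subscripts.

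\section{Definition of solutions}\label{section.def}
\subsection{Solutions to (CFD)}
The weight lost in a collision and the rate at which break-up produces weight are
\[
D(u,v):=m(u)+m(v)-\nu m(u,v),\qquad h(u):=B(u)\big(\beta m(u)-m(u)\big).
\]
Our hypotheses will ensure $D\ge0$ and $|h|\lesssim m$. By the \emph{discrete model} we mean $E=\N$ with counting measure, $m(i)=i$, $D\equiv0$ and $h\equiv0$. It contains \eqref{discrete} and its variants with mass-preserving collisional breakage.

\begin{definition}\label{def.weak}
A measurable function $f\ge0$ on $[0,T]\times\Omega\times E$ is a \emph{weak solution} to \eqref{CFD} with initial datum $f_0$ if the following hold.
\begin{enumerate}[label=(\roman*)]
\item We have $\sup_{t\le T}\|f_t\|<\infty$. For a.e.\ $u$, both $G^u(f)$ and $\Lambda^u(f)f^u$ belong to $L^1((0,T)\times\Omega)$.
\item For a.e.\ $u$ and all $t$,
\[
f^u_t=P_{a(u)t}f_0^u+\int_0^tP_{a(u)(t-r)}Q^u(f_r)\,dr.
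\]
\item For all $t$,
\[
\|f_t\|+\frac12\int_0^t\!\int_\Omega\iint KD\,f_r^uf_r^v\,du\,dv\,dx\,dr\le\|f_0\|+\int_0^t\!\int_\Omega\langle h,f_r\rangle\,dx\,dr.
\]
\end{enumerate}
It is called \emph{regular} if $\sup_{t\le T}\big(\|\rho_k(t)\|_1+\|\rho_k(t)\|_\infty\big)<\infty$ for every $k$.
\end{definition}

In the discrete model, (iii) only says that the total mass never exceeds its initial value. Under the moment bounds of a regular solution, (iii) holds with equality, as one sees by integrating (ii) against $m$.

\subsection{Solutions to the associated McKean--Vlasov SDE}
Consider the discrete model on $\R^d$ with $M:=\|f_0\|\in(0,\infty)$. For a nonnegative sequence $c=(c^j)$, put
\[
q_{il}(c):=\sum_jK(i,j)\frac{l\,\nu(i,j,\{l\})}{i+j}\,c^j+B(i)\frac{l\,\beta(i,\{l\})}{i}.
\]
Since $D=0$, $h=0$, and $K$ and $\nu$ are symmetric,
\begin{equation}\label{rates}
\sum_lq_{il}(c)=\Lambda^i(c),\qquad\sum_iq_{il}(c)\,i\,c^i=l\,G^l(c).
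\end{equation}
The position $X$ of a tagged unit of mass and the size $Y$ of its cluster are described by
\begin{equation}\label{MVSDE}\tag{MVSDE}
\begin{cases}
dX_t=\sqrt{2a(Y_t)}\,dW_t,\\[2pt]
dY_t=\displaystyle\int_{\N\times(0,\infty)}(l-Y_{t-})\,1_{\{z\le q_{Y_{t-},l}(f_t(X_t))\}}\,\Pi(dt,dl,dz),\\[8pt]
\mathbb P(X_t\in dx,\ Y_t=i)=M^{-1}i\,f^i_t(x)\,dx.
\end{cases}
\end{equation}
Here $W$ is a Wiener process and $\Pi$ is a Poisson random measure, with respect to a common filtration. The intensity of $\Pi$ is Lebesgue measure in $(t,z)$ and counting measure in $l$.

\begin{definition}\label{def.sde}
A \emph{weak solution} to \eqref{MVSDE} consists of a stochastic basis carrying $(W,\Pi)$, an adapted c\`adl\`ag process $(X,Y)$ in $\R^d\times\N$, and a measurable $f$ with the given $f_0$, such that \eqref{MVSDE} holds and
\[
\mathbb E\int_0^T1_{\{Y_t=i\}}\Lambda^i(f_t(X_t))\,dt<\infty\qquad\text{for every }i.
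\]
It is \emph{strong} if $(X,Y)$ is adapted to the completed filtration generated by $(X_0,Y_0,W,\Pi)$.
\end{definition}

\section{Main results}\label{section.main}
Let $C_0\ge1$ and $\theta,b\ge0$ be arbitrary constants. For $R\ge1$, set
\[
\kappa(R):=\sup_{u,v}\frac{K(u,v)}{(a(u)+a(v))\,(R+m(u)+m(v))}.
\]
Our hypotheses are as follows.
\begin{enumerate}
\item[(H1)] The measure $\nu(u,v,\cdot)$ is concentrated on $\{m\le m(u)+m(v)\}$, and $D\ge0$. The measure $\beta(u,\cdot)$ is concentrated on $\{m\le m(u)\}$, and $|h|\le C_0m$.
\item[(H2)] We have $a\ge C_0^{-1}m^{-\theta}$, $B\le C_0m^b$, and
\[
K(u,v)\le C_0\,(a(u)+a(v))\,(m(u)+m(v)).
\]
\item[(H3)] At least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\theta=0$.
\item $K(u,v)\le C_0(a(u)+a(v))(m(u)+m(v))^\gamma$ for some $\gamma\in[0,1)$ with $\gamma+\theta\frac{d-2}{2}<1$.
\item $\kappa(R)\to0$ as $R\to\infty$, and $\nu(u,v,\cdot)$ is concentrated on $\{a\le\min(a(u),a(v))\}$.
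\end{enumerate}
\item[(H4)] $f_0\ge0$, and $\langle m^k,f_0\rangle\in L^1(\Omega)\cap L^\infty(\Omega)$ for every $k$.
\end{enumerate}

\begin{remark}
In the discrete examples below, the rate $B$ may be any function of at most polynomial growth, and the fragment distribution is arbitrary.
\begin{enumerate}[label=(\roman*)]
\item Case (a) covers \eqref{discrete} for every kernel $K(i,j)\le C(i+j)$ and every sequence of diffusivities bounded above and below. By the gelation result quoted in the introduction, $i+j$ cannot be replaced by a higher power.
\item The coefficients \eqref{brownian} satisfy (b) for $d\le5$, with $\gamma=\theta=1/3$. The products of a collision are then restricted only by (H1).
\item Under (H2), $\kappa(R)\to0$ is the little-$o$ condition of \cite{HR}. The second condition in (c) holds for \eqref{discrete} if $a$ is non-increasing. Thus (c) covers \eqref{brownian} in every dimension. It also covers the free molecular coefficients $a(i)=i^{-2/3}$, $K(i,j)=(i^{1/3}+j^{1/3})^2(i^{-1}+j^{-1})^{1/2}$.
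\item For continuous sizes, take $E=(0,\infty)$, $m(y)=1+y$ and $\nu(y,z,\cdot)=\delta_{y+z}$. Then $D=1$. For mass-preserving break-up, $h(y)=B(y)(\beta(y,E)-1)$, so (H1) requires that fragments be produced at a rate $O(1+y)$. Every bounded binary fragmentation kernel has this property.
\item We do not know whether (H3) can be omitted when $\theta>0$.
\end{enumerate}
\end{remark}

\subsection{Global regular solutions to (CFD)}
\begin{theorem}\label{thm.existence}
Let $d\ge1$ and assume (H1)--(H4). Then, for every $T<\infty$, \eqref{CFD} has a regular solution on $[0,T]$ with initial datum $f_0$.
\end{theorem}

\subsection{Uniqueness and smoothness}
Only one of the two solutions in the next statement has to be regular.

\begin{theorem}\label{thm.uniqueness}
Assume (H1) and (H2). Let $f$ be a regular solution, with moments $\rho_k$, and let $\bar f$ be a weak solution. Then
\[
\|f_t-\bar f_t\|\le e^{C_ft}\,\|f_0-\bar f_0\|,\qquad C_f:=C_0\Big(1+8\sup_{r\le T}\|\rho_2(r)\|_\infty\Big).
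\]
In particular, under (H1)--(H4) there is exactly one weak solution with initial datum $f_0$.
\end{theorem}

\begin{corollary}\label{cor.smooth}
Consider the discrete model under (H1)--(H4). The unique weak solution exists for all times and conserves mass. All concentrations $f^i$ and all moments $\rho_k$ belong to $C^\infty((0,\infty)\times\overline\Omega)$.
\end{corollary}

\subsection{Strong solutions to (MVSDE)}
\begin{theorem}\label{thm.sde}
Consider the discrete model on $\R^d$ under (H1)--(H4), with $f_0\ne0$. Then \eqref{MVSDE} has a strong solution. Any two weak solutions with the same $(X_0,Y_0,W,\Pi)$ coincide almost surely.
\end{theorem}

\section{The truncated equation}\label{section.trunc}
For $n\in\N$, replace $K$, $B$ and $f_0$ by
\[
K_n(u,v):=K(u,v)1_{\{m(u)\le n,\,m(v)\le n\}},\qquad B_n:=B1_{\{m\le n\}},\qquad f_0^n:=f_01_{\{m\le n\}}.
\]
The hypotheses remain true with the same constants, and $\kappa$ does not increase. We denote the truncated reaction term by $Q_n$. From \eqref{compare} and (H2) we get
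\begin{equation}\label{dominate}
P_{a(u)t}\,z\lesssim m(u)^{\theta d/2}P_{Lt}\,z\qquad\text{for all }z\ge0,\ t>0.
\end{equation}

\begin{lemma}\label{lem.local}
The truncated equation has a solution $f^n\ge0$ on an interval $[0,T_n)$. It is supported in $\{m\le2n\}$ and regular on compact subintervals. If $T_n<\infty$, then $\|\rho_0(t)\|_1+\|\rho_0(t)\|_\infty$ is unbounded as $t\uparrow T_n$.
\end{lemma}
\begin{proof}
Let $Z$ be the Banach space of measurable functions on $\Omega\times\{m\le2n\}$ with $\langle1,|f|\rangle\in L^1\cap L^\infty$. By \eqref{dominate}, the operators $f\mapsto(P_{a(u)t}f^u)_u$ are bounded on $Z$, uniformly in $t$. By (H1) and (H2), $Q_n$ is the sum of a bounded linear map and a bounded quadratic map on $Z$.

On a given ball of $Z$, the truncated loss rate is bounded by a constant $c$. Write the equation as
\[
\partial_tf=(a\Delta-c)f+\big(Q_n(f)+cf\big).
\]
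The associated Picard map preserves nonnegativity. On a suitable ball it is a contraction, for a time that depends only on $n$ and on the norm of the datum in $Z$. Continuation gives the assertion.
\end{proof}

The next inequality is pointwise in $(t,x)$. It is stated in terms of
\[
\Gamma^u:=\int\big(a(u)+a(v)\big)m(v)f^v\,dv\le2\rho_1.
\]

\begin{lemma}\label{lem.moment}
Let $k\in\N$ and $R\ge1$, and put $\psi(y):=y(1+y/R)^k$ and $c_k:=k2^{k+1}$. If $f\ge0$ has finite moments of all orders, then
\[
\langle m,Q(f)\rangle\le C_0\rho_1,\qquad\langle\psi(m),Q(f)\rangle\le\int\big(c_k\kappa(R)\Gamma^u+C_0\big)\psi(m(u))f^u\,du.
\]
The same holds for $Q_n$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{weakform} and (H1). Let $\zeta(y):=(1+y/R)^k$. Since $\zeta$ is increasing, (H1) gives
\[
\nu[\psi(m)](u,v)\le\psi(m(u)+m(v)),\qquad B\big(\beta[\psi(m)]-\psi(m)\big)\le\zeta(m)h\le C_0\psi(m).
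\]
For $0<z\le y$, the convexity of $\zeta$ and the bound $\zeta(y+z)\le2^k\zeta(y)$ yield
\begin{align*}
\psi(y+z)-\psi(y)-\psi(z)&=y\big(\zeta(y+z)-\zeta(y)\big)+z\big(\zeta(y+z)-\zeta(z)\big)\\
&\le2yz\,\zeta'(y+z)\le\frac{c_k\,z\,\psi(y)}{R+y+z}.
\end{align*}
Hence, for $\varphi=\psi(m)$, the factor $K[\cdots]$ in \eqref{weakform} is at most
\[
c_k\kappa(R)\big(a(u)+a(v)\big)\big[m(v)\psi(m(u))+m(u)\psi(m(v))\big].
\]
The second bound follows by symmetry in $(u,v)$.
\end{proof}

\section{Proof of Theorem~\ref{thm.existence}}\label{section.existence}
Fix $n$ and a time $T'<T_n$ with $T'\le T$. Until we pass to the limit, $f$, $Q$, $G$ and $\rho_k$ refer to the truncated equation on $[0,T']$. No constant will depend on $n$ or $T'$. Define
\[
\omega_k(s):=s\,\sup_{t\le T'}\|P_s\rho_k(t)\|_\infty,\qquad\ell(s):=2+\log_+(1/s),\qquad s>0.
\]
Boundedness of $\omega_k$ is the scale-critical condition for a quadratic reaction term. The following improvement is the central estimate of the paper. It is proved in Section~\ref{section.claim}.

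\begin{claim}\label{claim}
For every $k\in\N$, we have $\omega_k(s)\lesssim_k\ell(s)^{-2}$ for $0<s\le T+1$.
\end{claim}

\textbf{Uniform bounds.} For $j\ge1$, (H1) and (H2) give
\begin{equation}\label{gain}
\begin{aligned}
\langle m^j,G(f)\rangle&\le C_0\iint(m(u)+m(v))^{j+1}f^uf^v\,du\,dv+2C_0\rho_{j+b}\\
&\lesssim_j(1+\rho_1)\,\rho_{j+1+b}.
\end{aligned}
\end{equation}
Let $k\in\N$, put $j=k+\theta d/2$, and let $k'\ge j+1+b$ be an integer. Drop the loss term in Definition~\ref{def.weak}(ii), apply \eqref{dominate}, and integrate against $m^k$. By \eqref{gain},
\[
\rho_k(t)\lesssim_kP_{Lt}\rho_j(0)+\int_0^t\big(1+\|\rho_1(r)\|_\infty\big)\,P_{L(t-r)}\rho_{k'}(r)\,dr.
\]
Since $L\ge1$ and $P_t$ is a contraction on $L^\infty$, Claim~\ref{claim} implies
\begin{equation}\label{volterra}
\|\rho_k(t)\|_\infty\lesssim_k1+\int_0^t\frac{1+\|\rho_1(r)\|_\infty}{(t-r)\,\ell(t-r)^2}\,dr.
\end{equation}
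The function $s^{-1}\ell(s)^{-2}$ is integrable on $(0,T)$. Taking $k=1$ and using Lemma~\ref{lem.gronwall}, we find $\|\rho_1(t)\|_\infty\lesssim1$. Then \eqref{volterra} bounds $\|\rho_k(t)\|_\infty$ for every $k$.

In particular $\Gamma^u\lesssim1$. Lemma~\ref{lem.moment} with $R=1$, integrated over $\Omega$, and Gronwall's inequality now bound the moments in $L^1$. Altogether,
\begin{equation}\label{uniform}
\sup_{t\le T'}\big(\|\rho_k(t)\|_1+\|\rho_k(t)\|_\infty\big)\lesssim_k1.
\end{equation}
By Lemma~\ref{lem.local}, $T_n>T$, so \eqref{uniform} holds with $T'=T$.

\medskip
\textbf{Passage to the limit.} From here on, $Q$ is again the full reaction term. The function $f^n$ solves \eqref{CFD} with the additional source $S^n:=Q_n(f^n)-Q(f^n)$. We have $m(u)+m(v)>n$ wherever $K_n\ne K$, and $m>n$ wherever $B_n\ne B$. Therefore
\[
\|S_t^n\|\lesssim\frac1n\int_\Omega\big(\rho_0\rho_3+\rho_{2+b}\big)\,dx\lesssim\frac1n,\qquad\|f_0^n-f_0\|\lesssim\frac1n.
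\]
Lemma~\ref{lem.stability}, whose proof is independent of this section, shows that $(f^n)$ is a Cauchy sequence for the norm $\sup_{t\le T}\|\cdot\|$.

The limit $f$ is nonnegative and satisfies \eqref{uniform} by Fatou's lemma. By interpolation, $\int_\Omega\langle m^k,|f^n_t-f_t|\rangle\,dx\to0$ for every $k$, uniformly in $t$. Together with the $L^\infty$ bounds in \eqref{uniform}, this gives $\sup_t\|Q_n(f_t^n)-Q(f_t)\|\to0$. Hence a version of $f$ satisfies (i) and (ii) of Definition~\ref{def.weak}, and then also (iii) with equality. \qed

\section{Details for the proof of Theorem~\ref{thm.existence}: Proof of Claim~\ref{claim}}\label{section.claim}
We continue to work with the truncated equation on $[0,T']$. Since $\omega_k(s)/s$ is non-increasing, it suffices to treat $s\in(0,1]$. For the same reason, the intermediate bounds on $\omega_k$ in Step~3 extend to $s\le T+1$. There are three steps.

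\medskip
\noindent\textbf{Step 1.} Let $\mu\ge1$ and $U:=(\mu-\Delta)^{-1}\rho_1$. If $\mu=1$, then $U\le\eta_0$, where
\[
\eta_0:=1+e^{(1+C_0)T}\|\langle m,f_0\rangle\|_\infty.
\]
For general $\mu$, suppose that $k\in\N$, $\eps\in(0,1)$, $R\ge1$ and $\eta>0$ satisfy
\begin{equation}\label{small}
U\le\eta\quad\text{on }[0,T']\times\Omega,\qquad2c_k\kappa(R)\eta\le\eps.
\end{equation}
Then
\begin{equation}\label{step1}
\omega_{k+1}(s)\lesssim_ke^{2\mu T}R^ks^{-\eps d/2}.
\end{equation}

\noindent\textbf{Step 2.} There is a constant $C_1=C_1(\Omega)$ with the following property. For $\lambda\in(0,1]$, put
\[
\alpha(\lambda):=\Big(2+C_1\int_\lambda^2z^{-d/2}\,dz\Big)^{-1},\qquad\rho^{<\lambda}:=\langle m1_{\{a<\lambda\}},f\rangle.
\]
Then, with a constant independent of $\lambda$,
\begin{equation}\label{step2}
\omega_1(s)\lesssim s^{\alpha(\lambda)}+\int_s^{T+1}\lambda\,\sup_{t\le T'}\|P_{\lambda\tau}\rho^{<\lambda}(t)\|_\infty\,d\tau.
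\end{equation}

\noindent\textbf{Step 3.} The claim holds in each of the cases (a), (b), (c) of (H3).

\medskip
Throughout the proofs we fix $x\in\Omega$ and abbreviate $g_r:=g(r,x,\cdot)$. Admissible test functions are defined in Appendix~\ref{appendix.heat}.

\subsection{Proof of Step 1}
Let $\sigma:=\langle am,f\rangle$. Then $0\le\sigma\le\rho_1$ and $\Gamma^u=\sigma+a(u)\rho_1$. Apply Lemma~\ref{lem.heat}(i) with $\phi=(\mu-\Delta)^{-1}\zeta$, $\zeta\in C_c^\infty(\Omega)$, and integrate against $m(u)\,du$. Using Lemma~\ref{lem.moment} and the positivity of the resolvent, we obtain
\[
\partial_tU=-\sigma+(\mu-\Delta)^{-1}\big(\mu\sigma+\langle m,Q(f)\rangle\big)\le-\sigma+(\mu+C_0)U.
\]
For $\mu=1$ this gives $U\le\eta_0$. For the truncated solution, both $\partial_tU$ and $\Delta U=\mu U-\rho_1$ are bounded. By elliptic regularity, $U$ is therefore admissible. Adding $a(u)\Delta U$ to the last display proves \eqref{idea} in the form
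\begin{equation}\label{potential}
(\partial_t+a(u)\Delta)U\le-\Gamma^u+(2\mu+C_0)U.
\end{equation}

Next, let
\[
H:=(1-\Delta)^{-1}g_s=\int_0^\infty e^{-r}g_{s+r}\,dr.
\]
Then $\Delta H\le H$ and $\|H\|_1=1$. Restricting the integral to $r\in[Ls,2Ls]$ and using \eqref{compare}, we see that $g_s\lesssim s^{-1}H$. By \eqref{gauss}, also $g_s\lesssim s^{-d/2}$. Combining these two bounds gives, uniformly in $\eps$,
\begin{equation}\label{green}
s\,g_s\lesssim s^{-\eps d/2}H^{1-\eps}.
\end{equation}

For $\iota>0$, the function
\[
\phi:=(\eta+U)^\eps(\iota+H)^{1-\eps}
\]
is admissible. The map $(y,z)\mapsto y^\eps z^{1-\eps}$ is concave, so the terms of $\Delta\phi$ that are quadratic in the gradients have a nonpositive sum. By \eqref{potential} and $U\le\eta$,
\begin{align*}
(\partial_t+a(u)\Delta)\phi&\le\Big(\eps\,\frac{(\partial_t+a(u)\Delta)U}{\eta+U}+(1-\eps)\frac{a(u)\Delta H}{\iota+H}\Big)\phi\\
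&\le\Big(-\frac{\eps}{2\eta}\Gamma^u+2\mu+C_0+1\Big)\phi.
\end{align*}
Apply Lemma~\ref{lem.heat}(i) with this $\phi$ and integrate against $\psi(m(u))\,du$, with $\psi$ as in Lemma~\ref{lem.moment}. By \eqref{small}, the negative term above absorbs the term $c_k\kappa(R)\Gamma^u$ of that lemma. Thus
\[
\frac{d}{dt}\int_\Omega\langle\psi(m),f_t\rangle\,\phi\le(2\mu+2C_0+1)\int_\Omega\langle\psi(m),f_t\rangle\,\phi.
\]
We have $\eta^\eps\le(\eta+U)^\eps\le2\eta^\eps$ and $R^{-k}m^{k+1}\le\psi(m)\le2^km^{k+1}$. Integrating in time and letting $\iota\downarrow0$ therefore gives
\[
\int_\Omega\rho_{k+1}(t)H^{1-\eps}\lesssim_ke^{2\mu T}R^k\int_\Omega\rho_{k+1}(0)H^{1-\eps}.
\]
By H\"older's inequality and $\|H\|_1=1$, the last integral is at most
\[
\|\rho_{k+1}(0)\|_{1/\eps}\le\|\rho_{k+1}(0)\|_1+\|\rho_{k+1}(0)\|_\infty.
\]
Now \eqref{step1} follows from \eqref{green}, since $x$ and $t$ are arbitrary.

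\subsection{Proof of Step 2}
Let $\chi(z):=e^{-(z-2)_+}$ and $I(\tau):=\int_{2\tau}^\infty\chi(r/\tau)g_r\,dr$. Restricting this integral to $[2L\tau,3L\tau]$ and using \eqref{compare}, we find $C_1=C_1(\Omega)$ such that
\begin{equation}\label{tail}
g_r\le C_1(\tau/r)^{d/2}\,\tau^{-1}I(\tau)\qquad\text{for }0<r\le2\tau.
\end{equation}
This fixes $C_1$. With $\alpha=\alpha(\lambda)\le1/2$, define
\begin{equation}\label{Phi}
\Phi(\tau):=\tau^{-\alpha}\int_{\lambda\tau}^\infty\chi(r/\tau)\,g_r\,dr,\qquad\tau>0.
\end{equation}
This function satisfies
\begin{equation}\label{Phi.bounds}
\alpha\,\Phi(\tau)\le\tau^{-\alpha}I(\tau),\qquad\tau^{1-\alpha}g_\tau\le C_1\Phi(\tau),\qquad\|\Phi(\tau)\|_1\le3\tau^{1-\alpha}.
\end{equation}
The first bound follows by integrating \eqref{tail} over $[\lambda\tau,2\tau]$. The second follows from \eqref{tail} with $r=\tau$. The third holds because $\int_0^\infty\chi=3$.

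We use $\Delta g_r=\partial_rg_r$ and integrate by parts in $r$. Since $\chi'=-\chi1_{(2,\infty)}$,
\begin{align}
\Delta\Phi&=\tau^{-\alpha}\big(-g_{\lambda\tau}+\tau^{-1}I(\tau)\big),\notag\\
\partial_\tau\Phi&=-\frac\alpha\tau\,\Phi+\tau^{-\alpha}\Big(-\lambda g_{\lambda\tau}+\int_{2\tau}^\infty\frac{r}{\tau^2}\,\chi(r/\tau)g_r\,dr\Big).\label{Phi.time}
\end{align}
The last integral is at least $2\tau^{-1}I(\tau)$. With the first bound in \eqref{Phi.bounds}, we obtain
\begin{equation}\label{super}
a\Delta\Phi-\partial_\tau\Phi\le(\lambda-a)\,\tau^{-\alpha}g_{\lambda\tau}\qquad\text{for every number }a\in(0,1].
\end{equation}

Fix $t_0\le T'$ and write $\tau=s+t_0-t$. The function $\phi_t:=\Phi(\tau)$ is admissible on $[0,t_0]$. Lemma~\ref{lem.heat}(i), Lemma~\ref{lem.moment} and \eqref{super} give
\[
\frac{d}{dt}\int_\Omega\rho_1(t)\phi_t\le C_0\int_\Omega\rho_1(t)\phi_t+\lambda\tau^{-\alpha}\,P_{\lambda\tau}\rho^{<\lambda}(t)(x).
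\]
Integrate over $[0,t_0]$. Use the second bound of \eqref{Phi.bounds} at $t=t_0$ and the third at $t=0$. The result is
\[
s^{1-\alpha}P_s\rho_1(t_0)(x)\lesssim\|\rho_1(0)\|_\infty+\int_s^{T+1}\lambda\tau^{-\alpha}\sup_{t\le T'}\|P_{\lambda\tau}\rho^{<\lambda}(t)\|_\infty\,d\tau.
\]
Multiplying by $s^\alpha$ and using $(s/\tau)^\alpha\le1$ proves \eqref{step2}.

\subsection{Proof of Step 3}
The Cauchy--Schwarz inequality on $\Omega\times E$ gives
\begin{equation}\label{interpolation}
\omega_k(s)^2\le\omega_j(s)\,\omega_{2k-j}(s)\qquad\text{for all }j,k\in\R.
\end{equation}
In each case we combine decay of one low moment with slow growth of all high moments.

\medskip
\noindent\textbf{Regarding (a).} Take $\lambda=C_0^{-1}$ and $\alpha=\alpha(\lambda)$. Then $\rho^{<\lambda}=0$, so $\omega_1(s)\lesssim s^\alpha$ by \eqref{step2}. Consequently,
\[
\|(\mu-\Delta)^{-1}\rho_1(t)\|_\infty\le\int_0^\infty e^{-\mu s}\frac{\omega_1(s)}{s}\,ds\lesssim\int_0^\infty e^{-\mu s}(s^{\alpha-1}+1)\,ds\lesssim\mu^{-\alpha}.
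\]
Given $k$, put $\eps=\alpha/d$, $R=1$ and $\eta=\eps/(2c_kC_0)$. Since $\kappa(1)\le C_0$, condition \eqref{small} holds for some $\mu\lesssim_k1$. By \eqref{step1}, $\omega_{k+1}(s)\lesssim_ks^{-\alpha/2}$ for every $k$. Now \eqref{interpolation} with $j=1$ gives $\omega_k(s)\lesssim_ks^{\alpha/4}$, which implies the claim.

\medskip
\noindent\textbf{Regarding (b).} We may assume $\theta>0$. Since $y^\gamma R^{1-\gamma}\le y+R$, we have $\kappa(R)\le C_0R^{\gamma-1}$. For given $s$ and $k$, condition \eqref{small} therefore holds with
\[
\mu=1,\qquad\eta=\eta_0,\qquad\eps=\frac1{\ell(s)},\qquad R=\big(2c_kC_0\eta_0\,\ell(s)\big)^{1/(1-\gamma)}.
\]
For this choice $s^{-\eps}\le e$, and \eqref{step1} becomes
\begin{equation}\label{loggrowth}
\omega_{k+1}(s)\lesssim_k\ell(s)^{k/(1-\gamma)}.
\end{equation}

By the condition in (b), we can fix numbers $p$ and $\xi$ such that
\[
p>\max\Big(0,\frac{d-2}2\Big),\qquad\frac{\theta}{1-\gamma}<\xi<\frac1p.
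\]
Then $\alpha(\lambda)\ge c\lambda^p$ for all $\lambda\in(0,1]$, with some $c>0$. We apply \eqref{step2} with $\lambda=\ell(s)^{-\xi}$. Its first term satisfies
\[
s^{\alpha(\lambda)}\le e\,\exp\big(-c\,\ell(s)^{1-\xi p}\big).
\]
For the second term, note that $a(u)<\lambda$ forces $m(u)>(C_0\lambda)^{-1/\theta}$. Hence $\rho^{<\lambda}\le(C_0\lambda)^{k/\theta}\rho_{k+1}$ for every $k$. Moreover, $\ell(\lambda\tau)\lesssim\ell(s)$ for $\tau\ge s$. By \eqref{loggrowth}, the second term is at most
\[
(C_0\lambda)^{k/\theta}\int_s^{T+1}\omega_{k+1}(\lambda\tau)\,\frac{d\tau}{\tau}\lesssim_k\ell(s)^{\,1-k\left(\frac\xi\theta-\frac1{1-\gamma}\right)}.
\]
We have $\xi p<1$ and $\xi/\theta>1/(1-\gamma)$, and $k$ is arbitrary. Thus $\omega_1(s)\lesssim_N\ell(s)^{-N}$ for every $N$. The claim follows from \eqref{interpolation} with $j=1$ and \eqref{loggrowth}.

\medskip
\noindent\textbf{Regarding (c).} Take $\mu=1$ and $\eta=\eta_0$. For given $k$ and $\eps$, condition \eqref{small} holds once $R$ is large. Hence
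\begin{equation}\label{epsgrowth}
\omega_k(s)\lesssim_{k,\eps}s^{-\eps}\qquad\text{for all }k\in\R,\ \eps>0.
\end{equation}

Let $\Phi$ be the function \eqref{Phi} with $\lambda=1$ and $\alpha=\alpha(1)$. By \eqref{super}, $\Delta\Phi\le\partial_\tau\Phi$. By \eqref{Phi.time} and \eqref{Phi.bounds}, $\tau\partial_\tau\Phi\ge-A\Phi$ with $A:=1+C_1$. For $t_0\le T'$, we use the label-dependent test function
\[
\phi^u_t:=a(u)^A\,\Phi\big(s+a(u)(t_0-t)\big).
\]
The first property of $\Phi$ gives $(\partial_t+a(u)\Delta)\phi^u\le0$. The second shows that $\phi^u_t$ is a non-decreasing function of $a(u)$. In particular, $\phi^u_t\le\Phi(\tau)$, where $\tau=s+t_0-t$.

By (H1) and the support condition in (c),
\[
\nu[m\phi](u,v)\le(m(u)+m(v))\min(\phi^u,\phi^v)\le m(u)\phi^u+m(v)\phi^v.
\]
So collisions make a nonpositive contribution to $\langle m\phi,Q(f)\rangle$. Break-up contributes at most $2C_0\Phi(\tau)\rho_{1+b}$. Since $\|P_r\rho_{1+b}\|_\infty\le\|P_\tau\rho_{1+b}\|_\infty$ for $r\ge\tau$, we obtain
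\[
\frac{d}{dt}\int_\Omega\langle m\phi_t,f_t\rangle\le2C_0\int_\Omega\Phi(\tau)\rho_{1+b}(t)\lesssim\tau^{-\alpha}\omega_{1+b}(\tau)\lesssim\tau^{-3/4}.
\]
The last step uses $\alpha\le1/2$ and \eqref{epsgrowth}. Integrating in time and using \eqref{Phi.bounds}, we get
\[
s^{1-\alpha}P_s\langle ma^A,f_{t_0}\rangle(x)\lesssim1.
\]
By (H2), this implies $\omega_{1-A\theta}(s)\lesssim s^\alpha$. Finally, \eqref{interpolation} with $j=1-A\theta$ and \eqref{epsgrowth} with $\eps=\alpha/2$ give $\omega_k(s)\lesssim_ks^{\alpha/4}$. Claim~\ref{claim} is proved in all three cases. \qed

\section{Proof of Theorem~\ref{thm.uniqueness}}\label{section.uniqueness}
We prove a version with source terms, which was used in Section~\ref{section.existence}. Let $S$ satisfy $\int_0^T\|S_r\|\,dr<\infty$. A \emph{solution with source $S$} is defined by adding $S$ to $Q(f)$ in Definition~\ref{def.weak}(ii), and $\int_0^t\int_\Omega\langle m,S_r\rangle\,dx\,dr$ to the right-hand side of (iii). For regular solutions, (iii) is again an equality. Theorem~\ref{thm.uniqueness} is the case of zero sources in the next lemma.

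\begin{lemma}\label{lem.stability}
Assume (H1) and (H2). Let $f$ be a regular solution with source $S$, and $\bar f$ a weak solution with source $\bar S$. With $\Sigma:=\int_0^T\|S_r-\bar S_r\|\,dr$, we have
\[
\|f_t-\bar f_t\|\le e^{C_ft}\big(\|f_0-\bar f_0\|+3\Sigma\big).
\]
\end{lemma}
\begin{proof}
Let $z:=(f-\bar f)_+$ and $\bar z:=(\bar f-f)_+$. Since $z\le f$, all moments of $z$ are bounded and integrable. We estimate $z$ from the equation and $\bar z$ from the balance (iii).

We have $0\le f-z\le\bar f$, and therefore
\begin{equation}\label{product}
f^uf^v-\bar f^u\bar f^v\le f^uf^v-(f^u-z^u)(f^v-z^v)\le z^uf^v+z^vf^u.
\end{equation}
The gain term is monotone, so $G(f)-G(\bar f)\le\widetilde G:=G(f)-G(f-z)$, and $\widetilde G\ge0$. By \eqref{product},
\[
\langle m,\widetilde G\rangle\le\iint K\,\big(m(u)+m(v)-D\big)z^uf^v\,du\,dv+\langle Bm+h,z\rangle.
\]
For the loss term, write
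\[
\Lambda^u(\bar f)\bar f^u-\Lambda^u(f)f^u=\big(\Lambda^u(\bar f)-\Lambda^u(f)\big)\bar f^u-\Lambda^u(f)(f^u-\bar f^u).
\]
It follows that
\[
1_{\{f^u>\bar f^u\}}\big(Q^u(f)-Q^u(\bar f)\big)\le\widetilde G^u+f^u\int K(u,v)\bar z^v\,dv-\Lambda^u(f)z^u.
\]
Each term on the right is integrable against $m(u)\,du\,dx\,dt$, because $f$ is regular and $K(u,v)\le4C_0m(u)m(v)$.

Apply Lemma~\ref{lem.heat}(ii) to $f^u-\bar f^u$ and integrate against $m(u)\,du$. The terms $Km(u)z^uf^v$ and $Bmz$ cancel, and we are left with
\begin{equation}\label{one}
\|z_t\|\le\|z_0\|+\Sigma+\int_0^t\!\!\int_\Omega\Big[\iint K\big(m(v)(z^u+\bar z^u)-Dz^u\big)f^v\,du\,dv+\langle h,z\rangle\Big].
\end{equation}
Next, subtract the equality (iii) for $f$ from the inequality (iii) for $\bar f$. Since $\|\bar f\|-\|f\|=\|\bar z\|-\|z\|$, \eqref{product} gives
\begin{equation}\label{two}
\|\bar z_t\|-\|z_t\|\le\|\bar z_0\|-\|z_0\|+\Sigma+\int_0^t\!\!\int_\Omega\Big[\iint KD\,z^uf^v\,du\,dv+\langle h,\bar z-z\rangle\Big].
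\end{equation}
Add twice \eqref{one} to \eqref{two}. The terms containing $D$ have a nonpositive sum, and $\int K(u,v)m(v)f^v\,dv\le4C_0m(u)\rho_2$. Hence
\[
\|f_t-\bar f_t\|\le\|f_0-\bar f_0\|+3\Sigma+C_f\int_0^t\|f_r-\bar f_r\|\,dr,
\]
and Gronwall's inequality applies.
\end{proof}

\section{Proof of Corollary~\ref{cor.smooth}}\label{section.smooth}
By uniqueness, the solutions for different $T$ are consistent. Mass conservation is the equality in Definition~\ref{def.weak}(iii). It remains to prove smoothness.

Call a sequence $(z^i)$ \emph{rapidly decreasing} in a normed space $Z$ if $\sum_ii^k\|z^i\|_Z<\infty$ for all $k$. Suppose that $Z$ is a Banach algebra of functions and that $(f^i)$ is rapidly decreasing in $Z$. Then so is $(Q^i(f))$. This follows from (H2) and from \eqref{gain}, applied to the sequence of numbers $\|f^i\|_Z$.

Let $\vartheta$ be a smooth function of time that vanishes near $0$. Then
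\[
(\partial_t-a(i)\Delta)(\vartheta f^i)=\vartheta Q^i(f)+\vartheta'f^i,
\]
with zero initial value. The substitution $t'=a(i)t$ turns this into the standard heat equation. It changes each parabolic H\"older norm by at most a power of $1/a(i)$, hence by at most a constant times a power of $i$.

For the heat equation, a bounded right-hand side gives a solution in the parabolic H\"older space of order $1/2$. A right-hand side of non-integer order $r$ that vanishes near $t=0$ gives a solution of order $r+2$ \cite[Chapter IV]{LSU}. Since $f$ is regular, $(f^i)$ is rapidly decreasing in $L^\infty((0,T)\times\Omega)$. By induction, it is rapidly decreasing in the H\"older spaces of all orders on $[\tau,T]\times\overline\Omega$, for every $\tau>0$. Thus each $f^i$ and each series $\rho_k$ is smooth. \qed

\section{Proof of Theorem~\ref{thm.sde}}\label{section.sde}
Let $f$ be the regular solution of \eqref{CFD}. Consider the first two lines of \eqref{MVSDE} with this $f$ frozen. For each $i$,
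\[
\sum_l\sup_{t,x}q_{il}(f_t(x))\le\sum_jK(i,j)\sup_{t,x}f_t^j(x)+B(i)<\infty.
\]
So, while $Y$ stays in a finite set, only finitely many atoms of $\Pi$ can matter. Between these atoms, $Y$ is constant and $X$ is an explicit function of $W$. This determines a unique solution, adapted to $(X_0,Y_0,W,\Pi)$, up to the times $\tau_n:=\inf\{t:Y_t>n\}$.

By (H1),
\[
\sum_l(l-i)\,q_{il}(f)\le\sum_jK(i,j)\,jf^j\le4C_0\,i\,\rho_2.
\]
Moreover, $\mathbb EY_0=M^{-1}\|\rho_2(0)\|_1<\infty$. Hence $\sup_n\mathbb E\,Y_{T\wedge\tau_n}<\infty$, and the solution does not explode.

We now identify its law. Let $V^l_{r,t}$ be the positivity-preserving evolution family generated by $a(l)\Delta-\Lambda^l(f_t)$. Decomposing according to the number of accepted atoms shows that $\pi^l_t:=\mathbb P(X_t\in\cdot\,,\,Y_t=l)$ is the minimal nonnegative solution of
\[
\pi^l_t=V^l_{0,t}\pi_0^l+\int_0^tV^l_{r,t}\sum_iq_{il}(f_r)\,\pi^i_r\,dr.
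\]
By \eqref{rates}, the measures $M^{-1}lf^l_t\,dx$ solve the same system, so they dominate $\pi^l_t$. Both families have total mass one, so they are equal. This yields a strong solution to \eqref{MVSDE}.

Conversely, take any weak solution, with densities $\bar f$. The number of accepted atoms that lead to the state $i$ exceeds the number that start from $i$ by at most one. Taking expectations and using \eqref{rates} and Definition~\ref{def.sde}, we see that $\bar f$ satisfies Definition~\ref{def.weak}(i). It\^o's formula for
\[
r\mapsto1_{\{Y_r=i\}}\big(P_{a(i)(t-r)}\varphi\big)(X_r),\qquad\varphi\in C_c^\infty(\R^d),
\]
gives (ii). Condition (iii) holds because $\|\bar f_t\|=M$.

Theorem~\ref{thm.uniqueness} now gives $\bar f=f$ almost everywhere. Since $X_t$ has a density, $(X,Y)$ solves the frozen equation, for which pathwise uniqueness was shown above. \qed

\appendix
\section*{Appendix}
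\section{Facts on the heat equation}\label{appendix.heat}
Put $v(t):=t^{d/2}$ if $\Omega=\R^d$, and $v(t):=\min(t,1)^{d/2}$ if $\Omega$ is smooth, bounded and connected. There is a constant $C=C(\Omega)\ge1$ such that, for all $t>0$ and $x,y\in\Omega$,
\begin{equation}\label{gauss}
\frac1{C\,v(t)}\,e^{-C|x-y|^2/t}\le g(t,x,y)\le\frac C{v(t)}\,e^{-|x-y|^2/(Ct)}.
\end{equation}
For the Neumann kernel, see \cite{Da,GS,CK}. With $L:=C^2$, these bounds imply
\begin{equation}\label{compare}
g(s,x,y)\le L\,(t/s)^{d/2}\,g(t,x,y)\qquad\text{whenever }t\ge Ls>0.
\end{equation}

We call $\phi:[0,t_0]\times\overline\Omega\to\R$ \emph{admissible} if it is bounded and Lipschitz, $\Delta\phi$ is bounded, and the Neumann condition holds in the weak sense. A smooth function of finitely many admissible functions is admissible.

\begin{lemma}\label{lem.heat}
Let $a>0$, $z_0\in L^1(\Omega)$, $F\in L^1((0,t_0)\times\Omega)$, and $z_t=P_{at}z_0+\int_0^tP_{a(t-r)}F_r\,dr$.
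\begin{enumerate}[label=(\roman*)]
\item For admissible $\phi$, the function $t\mapsto\int_\Omega z_t\phi_t$ is absolutely continuous, with derivative
\[
\int_\Omega z_t(\partial_t+a\Delta)\phi_t+\int_\Omega F_t\phi_t.
\]
\item For all $t$, we have $\int_\Omega(z_t)_+\le\int_\Omega(z_0)_++\int_0^t\int_\Omega1_{\{z_r>0\}}F_r\,dx\,dr$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be smooth and convex, with $J=0$ on $(-\infty,0]$ and $J'\le1$. For smooth compactly supported $z_0$ and $F$, integration by parts gives (i) and
\[
\int_\Omega J(z_t)\le\int_\Omega J(z_0)+\int_0^t\!\int_\Omega J'(z_r)F_r.
\]
Both statements extend to general data by approximation in $L^1$. Letting $J'$ increase to $1_{(0,\infty)}$ gives (ii).
\end{proof}

\section{A Gronwall lemma with integrable kernel}
\begin{lemma}\label{lem.gronwall}
Let $0\le k\in L^1(0,T)$ and $T'\le T$. Let $y\ge0$ be bounded and measurable on $[0,T']$, with
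\[
y(t)\le c+\int_0^tk(t-r)y(r)\,dr.
\]
Then $y\le2ce^{\mu T}$, where $\mu\ge0$ is any number such that $\int_0^Te^{-\mu r}k(r)\,dr\le1/2$.
\end{lemma}
\begin{proof}
The finite number $y^*:=\sup_te^{-\mu t}y(t)$ satisfies $y^*\le c+y^*/2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Am} H.~Amann. Coagulation-fragmentation processes. \emph{Arch. Ration. Mech. Anal.} 151 (2000), 339--366.
\bibitem{AW} H.~Amann and C.~Walker. Local and global strong solutions to continuous coagulation--fragmentation equations with diffusion. \emph{J. Differential Equations} 218 (2005), 159--186.
\bibitem{BC} J.~M. Ball and J.~Carr. The discrete coagulation-fragmentation equations: existence, uniqueness, and density conservation. \emph{J. Stat. Phys.} 61 (1990), 203--234.
\bibitem{BDD1} H.~Bouton, L.~Desvillettes and H.~Dietert. Global strong solutions for the triangular Shigesada-Kawasaki-Teramoto cross-diffusion system in three dimensions and parabolic regularisation for increasing functions. arXiv:2503.08186, 2025.
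\bibitem{BDD2} H.~Bouton, L.~Desvillettes and H.~Dietert. Simple proofs for the existence of smooth solutions to a reaction-diffusion system modeling reversible chemistry. arXiv:2605.23709, 2026.
\bibitem{Br} M.~Breden. Applications of improved duality lemmas to the discrete coagulation-fragmentation equations with diffusion. \emph{Kinet. Relat. Models} 11 (2018), 279--301.
\bibitem{BDF} M.~Breden, L.~Desvillettes and K.~Fellner. Smoothness of moments of the solutions of discrete coagulation equations with diffusion. \emph{Monatsh. Math.} 183 (2017), 437--463.
\bibitem{CDF} J.~A. Ca\~nizo, L.~Desvillettes and K.~Fellner. Regularity and mass conservation for discrete coagulation--fragmentation equations with diffusion. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010), 639--654.
\bibitem{CGV} M.~C. Caputo, T.~Goudon and A.~F. Vasseur. Solutions of the 4-species quadratic reaction-diffusion system are bounded and $C^\infty$-smooth, in any space dimension. \emph{Anal. PDE} 12 (2019), 1773--1804.
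\bibitem{CK} M.~Choulli and L.~Kayser. Gaussian lower bound for the Neumann Green function of a general parabolic operator. \emph{Positivity} 19 (2015), 625--646.
\bibitem{Da} E.~B. Davies. \emph{Heat Kernels and Spectral Theory}. Cambridge University Press, 1989.
\bibitem{DF} M.~Deaconu and N.~Fournier. Probabilistic approach of some discrete and continuous coagulation equations with diffusion. \emph{Stochastic Process. Appl.} 101 (2002), 83--111.
\bibitem{EMP} M.~Escobedo, S.~Mischler and B.~Perthame. Gelation in coagulation and fragmentation models. \emph{Comm. Math. Phys.} 231 (2002), 157--188.
\bibitem{FMT} K.~Fellner, J.~Morgan and B.~Q. Tang. Global classical solutions to quadratic systems with mass control in arbitrary dimensions. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 281--307.
\bibitem{GPR} S.~Grube, G.~Pang and M.~R\"ockner. On solutions to graphon McKean--Vlasov SDEs of Nemytskii-type. arXiv:2609.19084, 2026.
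\bibitem{GS} P.~Gyrya and L.~Saloff-Coste. Neumann and Dirichlet heat kernels in inner uniform domains. \emph{Ast\'erisque} 336 (2011).
\bibitem{HR} A.~Hammond and F.~Rezakhanlou. Moment bounds for the Smoluchowski equation and their consequences. \emph{Comm. Math. Phys.} 276 (2007), 645--670.
\bibitem{Ka} Ya.~I. Kanel. Solvability in the large of a system of reaction-diffusion equations with the balance condition. \emph{Differential Equations} 26 (1990), 331--339.
\bibitem{Kh} R.~Z. Khasminskii. On positive solutions of the equation $\mathfrak Au+Vu=0$. \emph{Theory Probab. Appl.} 4 (1959), 309--318.
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.
\bibitem{LM1} Ph.~Lauren\c{c}ot and S.~Mischler. Global existence for the discrete diffusive coagulation-fragmentation equations in $L^1$. \emph{Rev. Mat. Iberoamericana} 18 (2002), 731--745.
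\bibitem{LM2} Ph.~Lauren\c{c}ot and S.~Mischler. The continuous coagulation-fragmentation equations with diffusion. \emph{Arch. Ration. Mech. Anal.} 162 (2002), 45--99.
\bibitem{No99} J.~R. Norris. Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent. \emph{Ann. Appl. Probab.} 9 (1999), 78--109.
\bibitem{No04} J.~R. Norris. Brownian coagulation. \emph{Commun. Math. Sci.} 2 (2004), suppl.~1, 93--101.
\bibitem{PS} M.~Pierre and D.~Schmitt. Blowup in reaction-diffusion systems with dissipation of mass. \emph{SIAM J. Math. Anal.} 28 (1997), 259--269.
\bibitem{Re} F.~Rezakhanlou. Pointwise bounds for the solutions of the Smoluchowski equation with diffusion. \emph{Arch. Ration. Mech. Anal.} 212 (2014), 1011--1035.
\bibitem{Smol} M.~von Smoluchowski. Drei Vortr\"age \"uber Diffusion, Brownsche Molekularbewegung und Koagulation von Kolloidteilchen. \emph{Phys. Z.} 17 (1916), 557--571, 585--599.
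\bibitem{So} Ph.~Souplet. Global existence for reaction--diffusion systems with dissipation of mass and quadratic growth. \emph{J. Evol. Equ.} 18 (2018), 1713--1720.
\bibitem{Wr} D.~Wrzosek. Existence of solutions for the discrete coagulation-fragmentation model with diffusion. \emph{Topol. Methods Nonlinear Anal.} 9 (1997), 279--296.
\end{thebibliography}

\end{document}
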